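\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\Sh}{\mathbb S}
\newcommand{\X}{\mathcal X}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Resampling dynamics with graph distance]
{Tree-valued resampling dynamics with graph distance\\[2mm]
The Aldous diffusion and its stable relatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Remove a uniformly chosen leaf from a tree and attach it again at a
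random place. If the new place is next to another leaf, this is the
Moran model. If it is a uniformly chosen edge, it is the chain for
which Aldous conjectured in 1999 a diffusion limit in a space of
continuum trees.

We prove this conjecture in the sense of convergence of processes for
the Gromov--Hausdorff--Prohorov topology, with a polynomial rate in
equilibrium and, at positive times, from arbitrary initial trees. The
proof covers the two-parameter family of alpha-gamma attachment rules.
In particular, it yields a reversible diffusion on stable L\'evy trees
of every index in $(1,2]$.

Each limit is a function of the solution of a well-posed martingale
problem. Its transition function is explicit: sample a random number of
leaves, given by a death process of Kingman type, and grow a new tree
from the shape they span.
\end{abstract}

\maketitle

\section{Introduction}

Many random trees are equilibria of Markov chains that move one leaf at
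a time. In the Moran model a leaf of the genealogical tree dies and is
replaced by a sibling of another leaf. Greven, Pfaffelhuber and Winter
\cite{GPW13} showed that these evolving genealogies converge to a
diffusion in a space of metric measure spaces. Their method rests on
test functions defined by sampling, a duality with Kingman's coalescent
and a compact containment estimate. They suggested that it should also
apply to tree-valued chains from outside population genetics.

The best known such chain is that of Aldous \cite{Ald00,Sch02}. It acts
on binary trees with $n$ leaves and reattaches the removed leaf to a
uniformly chosen edge. With edges of length $n^{-1/2}$, its equilibrium
converges to the Brownian continuum random tree \cite{Ald93}. Aldous
conjectured that the chain, run for $n^2$ steps per unit of time,
converges to a diffusion on continuum trees \cite{Ald99}.

The difficulty lies in the metric. Genealogical distance is elapsed time
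and grows at constant speed between resampling events. Graph distance
is much rougher. A typical path is hit about $n^{3/2}$ times per unit
of time and each hit changes its length by $n^{-1/2}$. The quadratic
variation of its length is thus of order $\sqrt n$, and the test
functions of \cite{GPW13} cannot be used.

Two lines of work have dealt with this. L\"ohr, Mytnik and Winter
\cite{LMW20} discarded the metric and obtained a diffusion limit for the
shapes spanned by finite samples. Nussbaumer and Winter \cite{NW20}
extended this to Ford's model. Forman, Pal, Rizzolo and Winkel
\cite{FPRW23} kept the metric. From evolving interval partitions and
local times of stable processes, they constructed a stationary
continuous Markov process of rooted Brownian trees, the \emph{Aldous
diffusion}. They also proved that the stationary rooted chain converges
to it in finite-dimensional distributions. To our knowledge, convergence
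as a process, convergence out of equilibrium and the existence of a
corresponding diffusion on metric stable trees have remained open.

We settle these three problems for all alpha-gamma attachment rules
\cite{CFW09} with $0<\gamma\le\alpha<1$, in the rooted and the unrooted
setting. The shapes solve a well-posed martingale problem, and at all
positive times simultaneously they determine a compact metric tree
(Theorem~\ref{T1}). The chains converge to this tree-valued process in
path space (Theorem~\ref{T2}). The transition function is explicit and
has a bounded density (Theorem~\ref{T3}). Aldous' conjecture and its
stable analogue are special cases (Theorem~\ref{T4}). None of the
constructions in \cite{FPRW23} is used.

The idea is to measure how well a tree is approximated by the subtree
spanned by $k$ random leaves, with all edges of that subtree given
length $k^{-\gamma}$. The discrepancy between two sample sizes is a
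nonnegative function of sampled shapes, so the martingale problem does
apply to it. After multiplication by an exponential it is a
submartingale. Bounds on high moments at a fixed time therefore become
bounds that are uniform in time, at a polynomial cost which can be
summed over dyadic sample sizes.

The algebra in Sections~\ref{S:dual} and~\ref{S:finite} belongs to the
theory of up-down chains \cite{BO09,Ful09,Pet09,FRL}, and we claim no
novelty for it or for its consequences for mixing. Intertwinings for
the present chains appear in \cite{FPRW20,Sor24}. The form of the
transition function goes back to that of the Fleming--Viot process
\cite{EG93}. Scaling limits of the equilibrium trees are known from
\cite{Ald93,Mar08,CFW09,HM12,CH13}; we prove the quantitative version
that we need. Other diffusions and jump processes on real trees are
constructed in \cite{EPW06,EW06}.

\section{Main results (Theorems~\ref{T1}, \ref{T2} and~\ref{T3})}

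We introduce the chains and the state spaces in
Subsection~\ref{Sub:state}. The limit is defined in
Subsection~\ref{Sub:mp}, approximated in Subsection~\ref{Sub:conv} and
described explicitly in Subsection~\ref{Sub:long}. Throughout we fix
\[
 0<\gamma\le\alpha<1 .
\]
Constants $c,C>0$ may depend on $\alpha,\gamma$, on the order $p$ of a
moment, on an exponent $\eps>0$ and on a time horizon. They never depend
on numbers of leaves. We write $\|\cdot\|_p$ for the $L^p$-norm of a
random variable.

\subsection{State space: shapes and measure trees}\label{Sub:state}

We treat two settings together. In the \emph{unrooted} setting put
$n_0:=3$. For $n\ge n_0$ let $\T_n$ be the set of isomorphism classes of
finite trees with $n$ vertices of degree one, the \emph{leaves}, and no
vertex of degree two. In the \emph{rooted} setting put $n_0:=2$. Here
the trees have one further vertex of degree one, the \emph{root}, which
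does not count as a leaf. If $\gamma=\alpha$, we admit only trees with
maximal degree three. Note that $\T_{n_0}$ has a single element.

A \emph{$k$-sample} of $s\in\T_n$ is the subtree spanned by $k$ distinct
uniformly chosen leaves and the root, if there is one, with vertices of
degree two suppressed. We write $D_{n,k}(s,\cdot)$ for its law on
$\T_k$, and $D_n:=D_{n,n-1}$.

A \emph{location} of a tree is an edge or a vertex of degree at least
three. Following \cite{CFW09}, give each location a weight:
\begin{equation}\label{e:weights}
\begin{array}{ll}
 1-\alpha&\text{for an edge that ends in a leaf},\\
 \gamma&\text{for any other edge},\\
 (m-2)\alpha-\gamma&\text{for a vertex of degree }m\ge3.
\end{array}
\end{equation}
A \emph{growth step} picks a location proportionally to its weight and
attaches a new leaf there, subdividing the location if it is an edge.
Each step adds one to the total weight. Hence the total weight of a tree
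in $\T_n$ is $w_n=n-\alpha$ in the rooted and $w_n=n-2\alpha-\gamma$ in
the unrooted setting. Let $U_n$ be the kernel of a growth step from
$\T_n$ to $\T_{n+1}$, and put $U_{k,n}:=U_k\cdots U_{n-1}$. Let $\pi_n$
be the law of the tree with $n$ leaves grown from the element of
$\T_{n_0}$.

\begin{definition}[Resampling chain]
Put $c_{n_0}:=0$, $L_{n_0}:=0$ and, for $n>n_0$,
\[
 c_n:=n\,w_{n-1},\qquad L_n:=c_n\,(D_nU_{n-1}-I).
\]
The resampling chain $S^n=(S^n_t)_{t\ge0}$ is the Markov chain on $\T_n$
with generator $L_n$.
\end{definition}

Thus at rate $c_n\sim n^2$ a uniform leaf is removed and a growth step
is made.

\begin{remark}[Special cases]
The Aldous chain is the case $\alpha=\gamma=\frac12$. For
$\gamma=\alpha$ we get Ford's rule, and for $\gamma=1-\alpha$ Marchal's
rule \cite{Mar08}. The boundary case $\alpha=\gamma=0$, which we
exclude, is the shape process of the Moran model of \cite{GPW13}.
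\end{remark}

For $s\in\T_n$ let $\sh(s):=(D_{n,k}(s,\cdot))_{k\ge n_0}$, where the
entries with $k>n$ are zero. We use the product topology on such
sequences.

\begin{definition}[Shapes]
The space $\Sh$ of shapes is the set of all limits of sequences
$\sh(s_i)$ in which the number of leaves of $s_i$ tends to infinity. We
put $\widehat\Sh:=\Sh\cup\bigcup_n\sh(\T_n)$.
\end{definition}

Both spaces are compact and metrizable. An element $x=(x_k)$ of $\Sh$
consists of probability measures with $x_{k+1}D_{k+1}=x_k$.

Let $\K$ be the space of compact $\mathbb R$-trees with a Borel
probability measure, and a root in the rooted setting, up to isometries
preserving these data. Put
\[
 d(\X,\X'):=\inf\big\{d_{\mathrm H}(\X,\X')+W_1(\mu,\mu')
 +\text{distance of the roots}\big\}.
\]
The infimum is over isometric embeddings into a common metric space,
$d_{\mathrm H}$ is the Hausdorff distance and $W_1$ the Wasserstein
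distance of the two measures. The last term is absent in the unrooted
setting. On a space of diameter $\Delta$ the Prohorov distance satisfies
$d_{\mathrm{Pr}}^2\le W_1\le(1+\Delta)d_{\mathrm{Pr}}$. Hence $d$
generates the Gromov--Hausdorff--Prohorov topology, and $(\K,d)$ is
complete and separable because the Gromov--Hausdorff--Prohorov metric is
\cite{ADH13,EPW06}. Also $|\diam\X-\diam\X'|\le2d(\X,\X')$.

For $s\in\T_n$ let $\bar s\in\K$ be the tree $s$ with edges of length
$n^{-\gamma}$ and the uniform distribution on its leaves. One step of
the chain changes graph distances by a bounded amount and moves mass
$1/n$ along at most $n+1$ edges. Therefore
\begin{equation}\label{e:onestep}
 d(\bar s,\bar s')\le Cn^{-\gamma}\qquad
 \text{whenever }D_nU_{n-1}(s,s')>0 .
\end{equation}

\begin{definition}[Intrinsic metric]
A shape $x\in\Sh$ is metrizable if there is $\Theta(x)\in\K$ such that
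\[
 \sum_{s\in\T_k}x_k(s)\,d\big(\bar s,\Theta(x)\big)\longrightarrow0
 \qquad(k\to\infty).
\]
\end{definition}

In the other direction, let $\X\in\K$ be such that $k$ independent
points almost surely span a tree with $k$ leaves, for every $k\ge n_0$.
We then write $\sh(\X)$ for the sequence of laws of the combinatorial
types of these trees.

\subsection{The martingale problem (Theorem~\ref{T1})}\label{Sub:mp}

\begin{definition}[Polynomials and martingale problem]
A polynomial is a function
$\Phi^{k,\phi}(x):=\sum_{s}x_k(s)\phi(s)$ on $\widehat\Sh$, where
$k\ge n_0$ and $\phi:\T_k\to\mathbb R$. A c\`adl\`ag $\Sh$-valued process
$\xi$ solves the martingale problem if, for all $k$ and $\phi$,
\begin{equation}\label{e:mp}
 \Phi^{k,\phi}(\xi_t)-\int_0^t\Phi^{k,L_k\phi}(\xi_r)\,\mathrm dr,
 \qquad t\ge0,
\end{equation}
is a martingale.
\end{definition}

\begin{theorem}[Well-posed martingale problem]\label{T1}
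For every initial law on $\Sh$ the martingale problem has a unique
solution $\xi$, which is a Feller process with continuous paths. Almost
surely, $\xi_t$ is metrizable for all $t>0$, and
\[
 \X_t:=\Theta(\xi_t),\qquad t>0,
\]
is a continuous path in $\K$.
\end{theorem}

We call $\X$ the \emph{$(\alpha,\gamma)$-resampling diffusion}.

\begin{proposition}[Markov property and sample paths]\label{P:paths}
\mbox{}
\begin{itemize}
\item[(i)] For each $t>0$ we have $\xi_t=\sh(\X_t)$ almost surely.
Consequently $\X$ is a time-homogeneous Markov process.
\item[(ii)] Almost surely, $\X$ is locally H\"older continuous on
$(0,\infty)$ of every order less than $\gamma/4$.
\item[(iii)] If $\xi_0=x$ is metrizable, then $\X_t\to\Theta(x)$ in
probability as $t\downarrow0$.
\end{itemize}
\end{proposition}

\begin{remark}[The strong Markov property]
By \cite{FPRW23} the Aldous diffusion is not strongly Markov in $\K$: it
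fails at certain times when the tree has a ternary branch point.
Theorem~\ref{T1} represents it, at all positive times at once, as a
fixed function of a strong Markov process.
\end{remark}

\subsection{Particle approximation (Theorem~\ref{T2})}\label{Sub:conv}

Convergence at time zero requires that the initial metric is the
intrinsic one. We use the following quantitative form of this
requirement.

\begin{definition}[Regular trees]Random trees $S^n\in\T_n$ are regular if there is $\eta>0$ such that for
all $p<\infty$
\begin{equation}\label{e:reg}
 \big\|d(\bar S^n,\bar S^{n,k})\big\|_p\le Ck^{-\eta},
 \qquad n_0\le k\le n,
\end{equation}
where $S^{n,k}$ is a $k$-sample of $S^n$.
\end{definition}

\begin{theorem}[Convergence of the resampling chains]\label{T2}
Assume that $\sh(S^n_0)\Rightarrow\xi_0$ as $n\to\infty$.
\begin{itemize}
\item[(i)] For every $\delta>0$,
\[
 \big(\sh(S^n_t),\bar S^n_t\big)_{t\ge\delta}\Longrightarrow
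 (\xi_t,\X_t)_{t\ge\delta}
\]
in the Skorohod topology for paths in $\widehat\Sh\times\K$.
\item[(ii)] If the trees $S^n_0$ are regular, then $\xi_0$ is almost
surely metrizable, $\X$ is continuous at $0$ with $\X_0:=\Theta(\xi_0)$,
and (i) holds with $\delta=0$.
\item[(iii)] If $S_0^n$ has law $\pi_n$, then $S^n$ is stationary and
the assumptions above, including regularity, are satisfied. The chains
and their limit can then be coupled so that, for all $T,p<\infty$ and
$\eps>0$,
\[
 \Big\|\sup_{t\le T}d(\bar S^n_t,\X_t)\Big\|_p\le Cn^{\eps-\gamma/2}.
\]
\end{itemize}
\end{theorem}

\begin{remark}[Arbitrary initial trees]
Since $\widehat\Sh$ is compact, every sequence of initial trees
satisfies the assumption of (i) along a subsequence, and the theorem
holds along that subsequence. The rescaled initial trees need not be
bounded. For example, one may start from caterpillars.
\end{remark}

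\subsection{Long-term behavior (Theorem~\ref{T3})}\label{Sub:long}

Let $N=(N_t)$ be the death process on $\{n_0,n_0+1,\dots\}$ that jumps
from $k$ to $k-1$ at rate $c_k$, and let $\PP_n$ be its law started from
$n$. As $\sum_{k>n_0}1/c_k<\infty$, it can be started from $n=\infty$
and is then finite at positive times.

A \emph{growth sequence} from $s\in\T_k$ is the Markov chain
$(G_n)_{n\ge k}$ with $G_k=s$ and kernels $U_n$. We show in
Corollary~\ref{C:Gamma} that $(\sh(G_n),\bar G_n)$ converges almost
surely. Let $\Gamma_s$ be the law of the limit on $\Sh\times\K$, and
write $\Gamma$ for $\Gamma_s$ with $s\in\T_{n_0}$.

\begin{theorem}[Transition function and equilibrium]\label{T3}
If $\xi_0=x$ and $t>0$, then $(\xi_t,\X_t)$ has the law
\begin{equation}\label{e:trans}
 P_t(x,\cdot)=\sum_{k\ge n_0}\PP_\infty(N_t=k)\sum_{s\in\T_k}x_k(s)\,
 \Gamma_s .
\end{equation}
It depends continuously on $x$ in total variation, and
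\[
 P_t(x,\cdot)\le C(t)\,\Gamma,\qquad
 \|P_t(x,\cdot)-\Gamma\|_{\mathrm{TV}}\le Ce^{-c_{n_0+1}t},
\]
with constants that do not depend on $x$. In particular, $\Gamma$ is the
unique equilibrium of $(\xi,\X)$.
\end{theorem}

\subsubsection*{Outline}
Section~\ref{S:app} specializes the results to Brownian and stable
trees. Section~\ref{S:dual} contains the duality with the death process,
and Section~\ref{S:finite} the convergence of shapes. In
Section~\ref{S:static} we show that growth and sampling both preserve
the rescaled metric. Section~\ref{S:unif} makes this uniform in time.
Theorems~\ref{T1}--\ref{T3} are proved in Section~\ref{S:proofs}, and
the application in Section~\ref{S:proofapp}.

\section{Application: Brownian and stable trees (Theorem~\ref{T4})}
\label{S:app}

Let $\frac12\le\alpha<1$ and $\gamma=1-\alpha$, so that all edges have
the same weight. Growth is then Marchal's algorithm, whose rescaled
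trees converge in the Gromov--Hausdorff--Prohorov topology to a constant
multiple of the stable L\'evy tree of index $1/\alpha$
\cite{Mar08,HM12,CH13}. For $\alpha=\frac12$ this is the Brownian
continuum random tree.

\begin{theorem}[Aldous' conjecture and its stable analogue]\label{T4}
Let $(A^n_m)_{m\ge0}$ be the stationary discrete-time chain with kernel
$D_nU_{n-1}$, rooted or unrooted. Then
\[
 \big(\bar A^n_{\lfloor n^2t\rfloor}\big)_{t\ge0}\Longrightarrow
 (\X_t)_{t\ge0}
\]
in the Skorohod topology for paths in $\K$. The limit is a stationary,
reversible Markov process whose marginal law is that of a constant
multiple of the stable tree of index $1/\alpha$. Its paths are locally
H\"older continuous for $d$ of every order less than $(1-\alpha)/2$.
From arbitrary initial trees with convergent shapes, the chain converges
on $[\delta,\infty)$, for every $\delta>0$, to the process with
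transition function \eqref{e:trans}.
\end{theorem}

\begin{remark}[Identification with earlier constructions]
Let $\alpha=\gamma=\frac12$. In the rooted setting, $\X$ and the Aldous
diffusion of \cite{FPRW23} are continuous processes whose
finite-dimensional distributions are limits of the same chains. Hence
they agree in law, up to the choice of units for time and distance. In
the unrooted setting, $\xi$ is likewise the process of sampled shapes of
the algebraic diffusion of \cite{LMW20}. Theorem~\ref{T1} shows that
this diffusion carries a continuously evolving metric.
\end{remark}

\section{Duality}\label{S:dual}

Kernels are composed from left to right.

\begin{lemma}[Commutation relation]\label{L:comm}
For $n\ge n_0$ we have $U_nD_{n+1}=I+L_n/c_{n+1}$.
\end{lemma}

\begin{proof}
The case $n=n_0$ is trivial. Let $s\in\T_n$ with $n>n_0$, let $a$ be a
leaf of $s$, and let $\lambda_a$ be the location of $s-a$ at which $a$
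is attached. Attaching a leaf to $s$ and then removing $a$ amounts to
attaching a leaf to some location $\lambda$ of $s-a$. We claim that the
locations of $s$ which lead to $\lambda$ have total weight equal to the
weight of $\lambda$ in $s-a$, plus one if $\lambda=\lambda_a$.

This is clear for $\lambda\ne\lambda_a$. If $\lambda_a$ is a vertex, the
excess weight is $\alpha$ at that vertex plus $1-\alpha$ on the edge of
$a$. If $\lambda_a$ is an edge, the excess is
$\gamma+(\alpha-\gamma)+(1-\alpha)$. It comes from one half of the
subdivided edge, the subdividing vertex and the edge of $a$. This proves
the claim.

Attaching a leaf at $\lambda_a$ restores $s$. So does removing the new
leaf, which happens with probability $1/(n+1)$. Hence
\[
 U_nD_{n+1}=\frac1{n+1}I+\frac n{n+1}
 \Big(\frac1{w_n}I+\frac{w_{n-1}}{w_n}D_nU_{n-1}\Big).
\]
This is the assertion, since $w_n=w_{n-1}+1$.
\end{proof}

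The lemma gives $L_{n+1}D_{n+1}=D_{n+1}L_n$ and $U_nL_{n+1}=L_nU_n$. By
induction,
\begin{equation}\label{e:inter}
 L_nD_{n,k}=D_{n,k}L_k,\qquad U_{k,n}L_n=L_kU_{k,n}.
\end{equation}
In particular $\pi_nL_n=0$, and then $\pi_{n+1}D_{n+1}=\pi_n$. Moreover
$U_{j,n}D_n=(I+L_j/c_n)U_{j,n-1}$ for $j<n$, so that
\begin{equation}\label{e:UD}
 U_{j,n}D_{n,k}=\prod_{m=k+1}^n\Big(I+\frac{L_j}{c_m}\Big)\,U_{j,k},
 \qquad j\le k\le n .
\end{equation}

\begin{proposition}[Duality relation]\label{P:dual}
For $t\ge0$,
\begin{equation}\label{e:dual}
 e^{tL_n}=\sum_{k=n_0}^n\PP_n(N_t=k)\,D_{n,k}U_{k,n}.
\end{equation}
\end{proposition}

\begin{proof}
Put $M_k:=D_{n,k}U_{k,n}$. By \eqref{e:inter},
$L_nM_k=D_{n,k}L_kU_{k,n}$. This equals $c_k(M_{k-1}-M_k)$ for $k>n_0$
and vanishes for $k=n_0$. By the forward equation for $N$, the right side
$A_t$ of \eqref{e:dual} solves $\frac{\mathrm d}{\mathrm dt}A_t=L_nA_t$
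with $A_0=I$.
\end{proof}

\begin{lemma}[Bounds on the dual process]\label{L:death}
For $n\le\infty$ and $k>n_0$,
\begin{align}
 \PP_n(N_t\ge k)&\le\exp(Ck-ck^2t),\label{e:Nup}\\
 \PP_n(N_t<k)&\le2^{-k}\qquad\text{if }2k\le n\text{ and }kt\le c.
 \label{e:Nlow}
\end{align}
\end{lemma}

\begin{proof}
The holding time at $l$ is $E_l/c_l$, with independent standard
exponential variables $E_l$. We have
\[
 \EE\exp\Big(\frac{c_k}2\sum_{l\ge k}\frac{E_l}{c_l}\Big)
 \le\exp\Big(\sum_{l\ge k}\frac{c_k}{c_l}\Big)\le e^{Ck},
\]
which gives \eqref{e:Nup}. If $N_t<k$ and $2k\le n$, then
$E_k+\dots+E_{2k}\le c_{2k}t$. This has probability at most
$(c_{2k}t)^{k+1}/(k+1)!\le(Ckt)^{k+1}$.
\end{proof}

\begin{corollary}[Bounded density]\label{C:dens}
For $t>0$ there is $C(t)<\infty$ such that
$e^{tL_n}(s,\cdot)\le C(t)\pi_n$ for all $n$ and all $s\in\T_n$.
\end{corollary}

\begin{proof}
Every tree in $\T_k$ is reached by fewer than $k$ growth steps, each of
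probability at least $c/k$. Hence $\pi_k(s')\ge(c/k)^k$ for all
$s'\in\T_k$, and $D_{n,k}U_{k,n}(s,\cdot)\le(k/c)^k\pi_n$. Insert this
into \eqref{e:dual} and use \eqref{e:Nup}.
\end{proof}

\section{Convergence of shapes}\label{S:finite}

\begin{proposition}[The shape process]\label{P:shape}
The martingale problem is well-posed, and its solution is a Feller
process with continuous paths. If $\sh(S^n_0)\Rightarrow\xi_0$, then
$\sh(S^n)\Rightarrow\xi$ in the Skorohod topology on $[0,\infty)$. The
same holds along subsequences.
\end{proposition}

\begin{proof}
By \eqref{e:inter}, the process \eqref{e:mp} with $\sh(S^n)$ in place of
$\xi$ is a martingale for all $n\ge k$. A step of the chain changes a
sample only if the moved leaf belongs to it. So the jumps of this
martingale are at most $2k\max|\phi|/n$, and its predictable quadratic
variation grows at a rate bounded uniformly in $n$. The drift is bounded
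as well. As $\widehat\Sh$ is compact and its topology is generated by
countably many polynomials, $(\sh(S^n))_n$ is tight. All limit points
are continuous, take values in $\Sh$ and solve the martingale problem.
Every law on $\Sh$ arises as a limit of initial laws. To see this,
approximate $x\in\Sh$ by $\sh(s_i)$; for fixed $k$, an $n$-sample of
$s_i$ has a $k$-sample law that concentrates around $x_k$ as
$i\to\infty$ and then $n\to\infty$, because disjoint samples are
asymptotically independent. This gives existence.

For any solution, \eqref{e:mp} yields a finite linear system of
differential equations for conditional expectations. Solving it,
\begin{equation}\label{e:semigroup}
 \EE\big[\Phi^{k,\phi}(\xi_{r+t})\,\big|\,\xi_u,\,u\le r\big]
 =\Phi^{k,e^{tL_k}\phi}(\xi_r).
\end{equation}
On $\Sh$ the polynomials form a vector space, since
$\Phi^{k,\phi}=\Phi^{k+1,D_{k+1}\phi}$. They also form an algebra. Indeed,
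independent samples of sizes $k$ and $l$ from a large tree are disjoint
with probability close to one, and disjoint samples arise by splitting a
$(k+l)$-sample at random. Polynomials separate points, so they are dense
in $C(\Sh)$. Thus \eqref{e:semigroup} implies uniqueness, the Markov
property and the Feller property.
\end{proof}

\section{Growth and sampling preserve the metric}\label{S:static}

In a growth sequence we keep track of vertices. Those of $G_k$ persist
in $G_n$, its leaves remain leaves, and its edges become paths. Write
$r_n$ for the graph distance in $G_n$.

\subsection{Growth}

\begin{lemma}[Urn estimates]\label{L:urn}
Fix $\beta\in(0,1]$. Let $(Y_m)_{m\ge l}$ be an adapted process with
deterministic $Y_l>0$ and $Y_m\le w_m$. Suppose that, given the past,
$Y_{m+1}=Y_m+\beta$ with probability $Y_m/w_m$, and $Y_{m+1}=Y_m$
otherwise. For $l\le n\le2l$ and $p<\infty$,
\[
 \|Y_n\|_p\le C(1+Y_l),\qquad
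 \big\|Y_n-(n/l)^\beta Y_l\big\|_p\le C(1+Y_l)^{1/2}.
\]
Moreover, the family $(n^\beta/Y_n)_{n\ge l}$ is tight.
\end{lemma}

\begin{proof}
For $q>-Y_l/\beta$ put
$g_q(y):=\Gamma(q+y/\beta)/\Gamma(y/\beta)$, with Euler's Gamma function.
Since $g_q(y+\beta)=(1+q\beta/y)g_q(y)$, the process
\[
 g_q(Y_m)\prod_{i=l}^{m-1}(1+q\beta/w_i)^{-1}
\]
is a martingale. Also $g_q(y)\sim(y/\beta)^q$ as $y\to\infty$. Taking
$q=p$ gives the first bound, and taking a small negative $q$ gives the
tightness. For $q=1$ the martingale has bounded increments, and its
predictable quadratic variation at time $n\le2l$ is at most $CY_n$. The
Burkholder--Rosenthal inequality gives the second bound, because
$\prod_{i=l}^{n-1}(1+\beta/w_i)=(n/l)^\beta(1+O(1/l))$ and
$Y_l\le w_l$.
\end{proof}

\begin{proposition}[Growth estimate]\label{P:growth}
Let $(G_n)$ grow from $s\in\T_k$. For all $p<\infty$, $\eps>0$ and
$n\ge k$,
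\begin{equation}\label{e:growth}
 \big\|d(\bar s,\bar G_n)\big\|_p
 \le Ck^{\eps-\gamma/2}(1+\diam\bar s)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We may take $\eps<\gamma/2$ and $p\ge2/\eps$. In the first three steps
we assume $n\le2k$. Let $\Delta$ be the graph diameter of $s$, and note
that $s$ has at most $2k$ vertices.

\emph{Step 1 (New vertices are close to old ones).}
The tree $G_n$ consists of a subdivision of $s$ and of subtrees hanging
from it. Each hanging subtree is founded by a single leaf. Its weight,
including its stem but not the vertex where it is attached, is an urn as
in Lemma~\ref{L:urn} with $\beta=1$, started from $1-\alpha$. Its number
of leaves is this weight plus $\alpha$. The total weight of the edges
into which a given edge of $s$ has been divided is an urn with
$\beta=\gamma$. Let $H$ be the largest number of leaves in a hanging
subtree plus the largest length in $G_n$ of an edge of $s$. Bounding a
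maximum of $p$-th powers by their sum, we get
\begin{equation}\label{e:H}
 \|H\|_p\le Ck^{1/p}.
\end{equation}

Let $o$ be the root, or in the unrooted setting an inner vertex of $s$.
Define a map $f$ from the vertices of $G_n$ onto those of $s$ as
follows. It fixes the vertices of $s$. A new vertex lies on, or hangs
from, a location of $s$. We map it to that location if it is a vertex,
and to its endpoint farther from $o$ if it is an edge. Then
$r_n(v,f(v))\le H$ for all $v$.

\emph{Step 2 (Distances).}
For vertices $u\ne v$ of $s$, the total weight of the edges on the path
between them is an urn with $\beta=\gamma$. It differs from
$\gamma r_m(u,v)$ by at most two. Lemma~\ref{L:urn} gives
\[
 \Big\|\max_{u,v}\big|r_n(u,v)-(n/k)^\gamma r_k(u,v)\big|\Big\|_p
 \le Ck^{2/p}(1+\Delta)^{1/2}.
\]
Together with \eqref{e:H}, this shows that the distortion of $f$ for
the rescaled metrics has $L^p$-norm at most
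$Ck^{2/p-\gamma}(1+\Delta)^{1/2}$.

\emph{Step 3 (Masses).}
For an edge $e$ of $s$ let $B_e$ be the component of $s-e$ that does not
contain $o$, and let $j_e$ be its number of leaves. The locations in
$B_e$, together with $e$, have weight $j_e-\alpha$. The weight of the
part of $G_m$ grown from them is an urn with $\beta=1$. Adding $\alpha$,
we obtain the number of leaves that $f$ maps into $B_e$. So if $\mu_k$
and $\mu_n$ are the uniform laws on the leaves of $s$ and $G_n$,
\[
 \big\|f_*\mu_n(B_e)-\mu_k(B_e)\big\|_p\le C\sqrt{j_e}/k .
\]
On a tree, $W_1$ is the sum over edges of the edge length times the
difference of the masses beyond that edge. As $\sum_ej_e\le k\Delta$,
the Cauchy--Schwarz inequality gives, in $\bar s$,
\[
 \big\|W_1(f_*\mu_n,\mu_k)\big\|_p
 \le Ck^{-\gamma-1}\sum_e\sqrt{j_e}\le Ck^{-\gamma}\Delta^{1/2}.
\]
Glue $\bar s$ and $\bar G_n$ along the correspondence $f$. Since
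$\Delta=k^\gamma\diam\bar s$, Steps 2 and 3 prove \eqref{e:growth} for
$n\le2k$.

\emph{Step 4 (Iteration).}
Put $b_i:=1+\|\diam\bar G_{2^ik}\|_p$. By conditioning on $G_{2^ik}$,
\[
 b_{i+1}\le b_i+C(2^ik)^{\eps-\gamma/2}\,b_i^{1/2}.
\]
Hence $b_{i+1}^{1/2}-b_i^{1/2}\le C(2^ik)^{\eps-\gamma/2}$, and so
$\sup_ib_i\le Cb_0$. Summing the bounds for the successive doublings
gives \eqref{e:growth} for all $n$.
\end{proof}

Taking $k=n_0$, we see that under $\pi_n$ the rescaled diameter is
bounded in every $L^p$, uniformly in $n$.

\begin{corollary}[The limit of a growth sequence]\label{C:Gamma}
For every growth sequence, $(\sh(G_n),\bar G_n)$ converges almost surely
in $\widehat\Sh\times\K$. The bound \eqref{e:growth} also holds for the
limit tree.
\end{corollary}

\begin{proof}
Apply \eqref{e:growth}, conditionally on $G_l$, to all pairs
$l\le n\le2l$, with $p$ large. By the Borel--Cantelli lemma, almost
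surely $d(\bar G_l,\bar G_n)\le l^{-\gamma/4}$ for all such pairs with
$l$ large. So $(\bar G_n)$ is a Cauchy sequence, and the bound for its
limit follows from Fatou's lemma. By Lemma~\ref{L:comm} and
\eqref{e:inter}, $U_nD_{n+1,k}=D_{n,k}(I+L_k/c_{n+1})$. Thus every
polynomial evaluated at $\sh(G_n)$ is a bounded process with summable
drift, and it converges.
\end{proof}

\subsection{Sampling}

In general, a sample from $G_n$ is not related to $G_n$ in the same way
as an earlier member of the growth sequence. The commutation relation
lets us compare both trees with a much smaller one.

\begin{proposition}[Sampling estimate]\label{P:sample}
Let $(G_n)$ grow from $s\in\T_j$, let $j^2\le k\le n$, and let $G'$ be a
$k$-sample of $G_n$. For all $p<\infty$ and $\eps>0$,
\begin{equation}\label{e:sample}
 \big\|d(\bar G_n,\bar G')\big\|_p
 \le Cj^{\eps-\gamma/2}(1+\diam\bar s)^{1/2}.
\end{equation}
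In particular, if $G_n$ has law $\pi_n$, then for all $n_0\le k\le n$,
\begin{equation}\label{e:sampleeq}
 \big\|d(\bar G_n,\bar G')\big\|_p\le Ck^{\eps-\gamma/4}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{e:UD}, $G'$ has the law of the following tree. Apply $R$ steps
of the resampling chain on $\T_j$ to $s$, and then grow the result to
$k$ leaves. Here $R$ is a sum of independent Bernoulli variables with
means $c_j/c_m$, $k<m\le n$. Its mean is at most $Cj^2/k\le C$, so all
its moments are bounded. By \eqref{e:onestep} the $R$ steps move
$\bar s$ by at most $CRj^{-\gamma}$. Hence Proposition~\ref{P:growth}
bounds $\|d(\bar s,\bar G')\|_p$ by the right side of \eqref{e:sample}.
It bounds $\|d(\bar s,\bar G_n)\|_p$ in the same way, and
\eqref{e:sample} follows.

For \eqref{e:sampleeq} condition on $G_j$ with
$j=\lfloor\sqrt k\rfloor$. The cases $k<n_0^2$ follow from the bound on
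the diameter.
\end{proof}

\subsection{The limit tree determines its shape}

An edge of a sample could shrink to a point in the limit. We show that
in equilibrium this does not happen.

\begin{proposition}[No edge collapses]\label{P:nondeg}
For $\Gamma$-almost all $(x,\X)$ we have $x=\sh(\X)$.
\end{proposition}

\begin{proof}
Let $(G_n)$ grow from $\T_{n_0}$, and fix a sample size $k$.

\emph{Step 1 (Paths have small weight).}
Let $V_j$ be the largest total weight of the edges and inner vertices on
a path of $G_j$ between two vertices of degree one. For a fixed path
this weight is an urn with $\beta=\alpha$. Let $j\le n\le2j$. A path in
$G_n$ consists of a part of such a path of $G_j$ and of at most two
pieces inside hanging subtrees. So Lemma~\ref{L:urn} and \eqref{e:H}
show that $v_n:=1+n^{-\alpha}\|V_n\|_p$ satisfies
\[
 v_n\le v_j+Cj^{2/p-\alpha/2}\,v_j^{1/2}.
\]
For $p>4/\alpha$ we conclude as in Step 4 of the proof of
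Proposition~\ref{P:growth} that $\EE V_j\le Cj^\alpha=o(j)$. By
\eqref{e:weights}, the vertices on a path and all edges incident to them
have total weight at most $C(1+V_j)$.

\emph{Step 2 (Edges of a sample are long).}
The locations of $G_j$ through which the leaves $j+1,j+2,\dots$ are
attached form a P\'olya sequence, which is exchangeable. Choose $k$
leaves of $G_n$ uniformly. As $n\to\infty$, the law of their locations
$\lambda_1,\dots,\lambda_k$ in $G_j$ tends to that of the first $k$
terms of this sequence. That law is within $k^2/w_j$ in total variation
of the law of independent draws proportional to the weights.

Consider the event that some $\lambda_i$ is a vertex of, or an edge
incident to, the subtree spanned by the root, if any, and the other
locations, where edges are taken with their endpoints. That subtree is
covered by $k$ paths. By Step 1, the probability of this event tends to
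zero as $n\to\infty$ and then $j\to\infty$. On its complement, all
branch points of the sample are vertices of $G_j$, and every edge of the
sample contains a whole edge of $G_j$.

By the last part of Lemma~\ref{L:urn}, the lengths in $\bar G_n$ of the
finitely many edges of $G_j$ are bounded away from zero in probability.
Hence so is the length in $\bar G_n$ of the shortest edge of the sample.

\emph{Step 3 (Conclusion).}
Let $\sigma_n\in\T_k$ be the sample, and $R_n$ the matrix of distances
in $\bar G_n$ between the sampled leaves and the root, if any. Take a
limit point in law $(x,\X,\sigma,R)$ of
$(\sh(G_n),\bar G_n,\sigma_n,R_n)$. Given $(x,\X)$, the tree $\sigma$
has law $x_k$, and $R$ is the distance matrix of $k$ independent points
of $\X$ and the root. By Step 2, $R$ is the distance matrix of a tree of
type $\sigma$ whose edges all have positive length. Such a matrix
determines $\sigma$. Thus the $k$-th entry of $\sh(\X)$ is $x_k$.
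\end{proof}

\section{Limit points have continuous paths}\label{S:unif}

We first carry regularity from time zero to later fixed times, and then
make it uniform in time.

\begin{lemma}[Regularity propagates]\label{L:prop}
If the trees $S^n_0$ are regular, then so are the trees $S^n_t$, with an
exponent and constants that do not depend on $t\ge0$.
\end{lemma}

\begin{proof}
Let \eqref{e:reg} hold for $S^n_0$, with $\eta\le\gamma/3$. Taking
$k=n_0$, we see that $S^n_0$ and all its samples have rescaled diameters
bounded in every $L^p$. Given $S^n_0$, a $k$-sample of $S^n_t$ has the
law
\begin{equation}\label{e:samplet}
 e^{tL_n}D_{n,k}=D_{n,k}e^{tL_k}
 =\sum_i\PP_k(N_t=i)\,D_{n,i}U_{i,k},
\end{equation}
by \eqref{e:inter} and \eqref{e:dual}. The case $k=n$ describes $S^n_t$
itself. By Proposition~\ref{P:growth}, all these trees have rescaled
diameters bounded in every $L^p$. We may therefore assume that $k$ is
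large. By the Cauchy--Schwarz inequality we may also ignore events of
probability $e^{-c\sqrt k}$.

Put $j:=\lfloor\sqrt k\rfloor$. By \eqref{e:Nup} there is a constant $A$
such that $\PP_n(N_t>j)\le e^{-j}$ for $t\ge A/j$. For such $t$, outside
this event, $S^n_t$ is grown from a tree with $j$ leaves whose rescaled
diameter is bounded in $L^p$. Proposition~\ref{P:sample} then gives the
bound $Cj^{-\gamma/3}$.

Now let $t<A/j$. By \eqref{e:Nlow} and \eqref{e:samplet}, each of
$S^n_t$ and its $k$-sample is, in joint law with $S^n_0$, grown from a
sample of $S^n_0$ of size at least $cj$, except on an event of
probability $2^{-cj}$. By \eqref{e:reg} and
Proposition~\ref{P:growth}, each is within $Cj^{-\eta}$ of $\bar S^n_0$
in $L^p$. So \eqref{e:reg} holds for $S^n_t$ with exponent $\eta/2$.
\end{proof}

For $k\le l$ define the polynomial
\[
 \Psi_{k,l}(x):=\sum_{s\in\T_l}x_l(s)\sum_{s'\in\T_k}
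 D_{l,k}(s,s')\,d(\bar s,\bar s').
\]
Using nested samples we see that
\begin{equation}\label{e:tri}
 \Psi_{k,m}\le\Psi_{k,l}+\Psi_{l,m},\qquad k\le l\le m,
\end{equation}
on $\Sh$ and on shapes of trees with at least $m$ leaves.

\begin{proposition}[Uniform approximation by samples]\label{P:unif}
If the trees $S^n_0$ are regular, then there is $\eta>0$ such that for
all $p,T<\infty$ and $n_0\le k\le l\le n$,
\begin{equation}\label{e:unif}
 \Big\|\sup_{0\le t\le T}\Psi_{k,l}\big(\sh(S^n_t)\big)\Big\|_p
 \le Ck^{-\eta}.
\end{equation}
For arbitrary initial trees the same holds with the supremum over
$[\delta,T]$, for any $\delta>0$, with $C$ depending on $\delta$.
\end{proposition}

\begin{proof}
Let $k<l\le2k$ and put $Z_t:=\Psi_{k,l}(\sh(S^n_t))$. By Jensen's
inequality, the triangle inequality and Lemma~\ref{L:prop}, there is
$\eta>0$ with $\|Z_t\|_p\le Ck^{-2\eta}$ for all $t$ and $p$.

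We have $\Psi_{k,l}=\Phi^{l,\phi}$ with $\phi\ge0$, and
$L_l\phi\ge-c_l\phi$. By \eqref{e:inter}, $e^{c_lt}Z_t$ is therefore a
nonnegative submartingale. Cover $[0,T]$ by intervals of length $1/c_l$
and apply Doob's inequality on each of them. For $p\ge2$ this gives
\[
 \EE\sup_{t\le T}Z_t^p\le C(1+c_lT)\,k^{-2\eta p}\le Ck^{2-2\eta p}.
\]
For $p\ge2/\eta$, and hence for all $p$, this is \eqref{e:unif} when
$l\le2k$. The general case follows from \eqref{e:tri} by summing over
doublings.

By \eqref{e:sampleeq} the stationary chains have regular initial trees.
By Corollary~\ref{C:dens}, the law of any chain on $[\delta,T]$ is at
most $C(\delta)$ times that of the stationary one. This proves the last
assertion.
\end{proof}

\section{Proofs of the main results (Theorems~\ref{T1}, \ref{T2}
and~\ref{T3})}\label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T1} and Theorem~\ref{T2}(i), (ii)]
The assertions about $\xi$ alone are in Proposition~\ref{P:shape}. By
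its proof, every solution $\xi$ is a limit of processes $\sh(S^n)$. Let
$J=[\delta,T]$, where $\delta>0$ in general and $\delta=0$ if the
initial trees are regular.

Let $\mathcal P$ be the space of probability measures on $\K$ with finite
first moment. With its Wasserstein distance $W$ it is complete and
separable. Let $\Theta_k(x)\in\mathcal P$ be the law of $\bar s$ when $s$
has law $x_k$. The map $\Theta_k$ is continuous, and
\[
 W\big(\Theta_k(x),\Theta_l(x)\big)\le\Psi_{k,l}(x),\qquad
 \Theta_n(\sh(s))=\delta_{\bar s}\quad(s\in\T_n).
\]
Thus Proposition~\ref{P:unif} with $l=n$ gives
\begin{equation}\label{e:app1}
 \EE\sup_{t\in J}W\big(\Theta_k(\sh(S^n_t)),\delta_{\bar S^n_t}\big)
 \le Ck^{-\eta}.
\end{equation}

Since $\Psi_{k,l}$ is continuous and $\xi$ has continuous paths, the
bound \eqref{e:unif} passes to the limit:
\[
 \Big\|\sup_{t\in J}\Psi_{k,l}(\xi_t)\Big\|_p\le Ck^{-\eta},
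 \qquad k\le l<\infty .
\]
Take $p$ large, apply the Borel--Cantelli lemma to all pairs
$k\le l\le2k$, and use \eqref{e:tri}. We find that almost surely
$\Theta_k(\xi_t)$ is a Cauchy sequence, uniformly in $t\in J$. Its limit
$\vartheta_t$ is a continuous path in $\mathcal P$, and
\begin{equation}\label{e:app2}
 \EE\sup_{t\in J}W\big(\Theta_k(\xi_t),\vartheta_t\big)\le Ck^{-\eta}.
\end{equation}

For fixed $k$ we have
$(\sh(S^n),\Theta_k(\sh(S^n)))\Rightarrow(\xi,\Theta_k(\xi))$. By
\eqref{e:app1}, \eqref{e:app2} and the approximation theorem for weak
convergence \cite[Theorem~3.2]{Bil99},
\[
 \big(\sh(S^n_t),\delta_{\bar S^n_t}\big)_{t\in J}\Longrightarrow
 (\xi_t,\vartheta_t)_{t\in J}.
\]
The Dirac measures form a closed subset of $\mathcal P$ that is
isometric to $\K$. Hence almost surely $\vartheta_t=\delta_{\X_t}$ for
all $t\in J$, with a continuous path $\X$ in $\K$. The convergence
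$\Theta_k(\xi_t)\to\delta_{\X_t}$ says precisely that $\xi_t$ is
metrizable with $\Theta(\xi_t)=\X_t$. Finally let $T\to\infty$ and, for
Theorem~\ref{T1}, $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}(iii)]
Stationarity was noted after \eqref{e:inter}. The initial shapes
converge by Corollary~\ref{C:Gamma}, and regularity is
\eqref{e:sampleeq}.

For the rate we use the coupling of intertwined chains from
\cite{DF90}. Let $k<n\le2k$, and put $Q:=I+L_k/c_n$,
$P:=I+L_n/c_n$ and $U:=U_{k,n}$. These are stochastic matrices with
$QU=UP$. Let $(a_0,b_0)$ have law $\pi_k(a)U(a,b)$. Given
$(a_m,b_m)$, draw $b_{m+1}$ from $P(b_m,\cdot)$. Then choose
$a_{m+1}=a'$ with probability
\[
 \frac{Q(a_m,a')\,U(a',b_{m+1})}{(QU)(a_m,b_{m+1})}.
\]
Clearly $(b_m)$ is a $P$-chain. By induction, $b_m$ has law
$U(a_m,\cdot)$ given $a_0,\dots,a_m$, and $(a_m)$ is a $Q$-chain. Run
the pair with an independent Poisson clock of rate $c_n$. This couples
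the stationary chains $S^k$ and $S^n$ so that after every step the pair
has the law of $(G_k,G_n)$. Hence
\[
 \EE\sup_{t\le T}d(\bar S^k_t,\bar S^n_t)^p
 \le(1+c_nT)\,\EE\,d(\bar G_k,\bar G_n)^p
 \le Ck^{2+p(\eps-\gamma/2)} .
\]
Taking $p$ large, the $L^p$-norm of the supremum is at most
$Ck^{2\eps-\gamma/2}$.

Couple each $S^n$, $n>n_0$, in this way to $S^k$, where $k$ is the
largest number of the form $2^in_0$ below $n$. These pairs form a tree,
so the couplings can be glued together. Summing over $i$ shows that
$\bar S^n$ converges locally uniformly in time, at the stated rate. By
(ii) the limit has the law of $\X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Start the chains from trees whose shapes converge to $x$, and let
$n\to\infty$ in \eqref{e:dual}. The law of $N_t$ under $\PP_n$ tends to
its law under $\PP_\infty$. By Corollary~\ref{C:Gamma}, the image of
$U_{k,n}(s,\cdot)$ in $\widehat\Sh\times\K$ tends to $\Gamma_s$. With
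Theorem~\ref{T2}(i) this gives \eqref{e:trans}.

Continuity in total variation follows by dominated convergence. The
bound $P_t(x,\cdot)\le C(t)\Gamma$ is the limit of
Corollary~\ref{C:dens}, and $\Gamma$ is invariant by
Theorem~\ref{T2}(iii). The term $k=n_0$ in \eqref{e:trans} is a multiple
of $\Gamma$. So the total variation distance to $\Gamma$ is at most
$\PP_\infty(N_t>n_0)$. This is at most $Ce^{-c_{n_0+1}t}$, because the
sum of the holding times above $n_0+1$ has a finite exponential moment
of order $c_{n_0+1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:paths}]
(i) Proposition~\ref{P:nondeg} and the density bound in
Theorem~\ref{T3} give $\xi_t=\sh(\X_t)$ almost surely. As
$\X_t=\Theta(\xi_t)$, each of $\xi_t$ and $\X_t$ is a fixed function of
the other. So $\X$ inherits the Markov property from $\xi$.

(ii) By the density bound it is enough to treat the stationary process.
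By \eqref{e:trans}, we may generate $\X_t$ from $\xi_0$ by drawing $N_t$,
then a tree $s$ from the entry of $\xi_0$ with index $N_t$, and then the
limit of a growth sequence from $s$. Given $N_t=k$, the limit
$n\to\infty$ of \eqref{e:sampleeq} and Corollary~\ref{C:Gamma} give
\begin{equation}\label{e:holder}
 \|d(\X_0,\bar s)\|_p\le Ck^{\eps-\gamma/4},\qquad
 \|d(\bar s,\X_t)\|_p\le Ck^{\eps-\gamma/2}.
\end{equation}
By \eqref{e:Nlow} with $k=\lfloor c/t\rfloor$, we have
$\EE_\infty N_t^{-q}\le Ct^q$ for each $q>0$ and $t\le1$. Hence
$\|d(\X_0,\X_t)\|_p\le Ct^{\gamma/4-\eps}$ for all $p$. The
Kolmogorov--Chentsov criterion gives the claim.

(iii) With $s$ as in (ii), now drawn from $x_k$, Corollary~\ref{C:Gamma}
gives
\[
 \EE\big[d(\Theta(x),\X_t)\,\big|\,N_t=k\big]
 \le\sum_sx_k(s)\Big(d(\Theta(x),\bar s)
 +Ck^{-\gamma/3}(1+\diam\bar s)^{1/2}\Big).
\]
The right side tends to zero as $k\to\infty$, and $N_t\to\infty$ as
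$t\downarrow0$.
\end{proof}

\section{Proof of the application (Theorem~\ref{T4})}\label{S:proofapp}

Let $S^n$ be the chain $A^n$ run with an independent Poisson clock of
rate $c_n$. Since $c_n/n^2\to1$, the time of ring number
$\lfloor n^2t\rfloor$ tends to $t$, locally uniformly in probability.
The limit in Theorem~\ref{T2} is continuous, so both convergence
statements follow from that theorem. The Markov property is
Proposition~\ref{P:paths}(i). The marginal law is identified by the
results on Marchal's algorithm quoted in Section~\ref{S:app}.

Label the leaves of a growth sequence from $\T_{n_0}$ in order of
appearance. As all edges have weight $\gamma$, the probability of a
labelled tree with $n$ leaves is proportional to
\[
 \prod_{v\text{ inner vertex}}\ \gamma\prod_{m=3}^{\deg v-1}
 \big((m-2)\alpha-\gamma\big).
\]
This does not depend on the labels. Hence $(G_k,G_n)$ has the same law
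as the pair formed by a $k$-sample of $G_n$ and $G_n$ itself.

For $k=n-1$ this says that
$\pi_n(s)D_n(s,s')=\pi_{n-1}(s')U_{n-1}(s',s)$. So the chains are
reversible, and therefore so is their limit. For general $k$ it shows,
with Proposition~\ref{P:growth}, that the exponent $\gamma/4$ in
\eqref{e:sampleeq} and \eqref{e:holder} can be replaced by $\gamma/2$.
The proof of Proposition~\ref{P:paths}(ii) then gives H\"older
continuity of every order less than $\gamma/2=(1-\alpha)/2$. \qed

\end{document}
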